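\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm,mathtools}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\term}[1]{{\bf #1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EX}{\mathsf{E}}
\newcommand{\PR}{\mathsf{P}}
\newcommand{\page}{\mathbb{P}}
\newcommand{\book}{\mathbb{B}}
\newcommand{\hm}{\mathrm{hm}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1 \rangle}

\begin{document}

\title[Critical Ising model on a three-page book]
{Critical Ising model on a three-page book:\\
long-range order for arbitrarily weak gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}

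\begin{abstract}
We study the critical square lattice Ising model on a book, that is, on $N$
half-planes glued along a common line. We prove that it has long-range order
for every $N \ge 3$, every nonnegative coupling along the line, and every
positive coupling of the half-planes to the line. In particular the
homogeneous three-page book is magnetized at the critical temperature of the
plane. This was predicted in the physics literature, and had been proven by
Duminil-Copin, Garban, and Tassion when either the number of pages or the
coupling along the line is large. Our tool is a discrete $1$-form built from
the fermion of one page, with the conditional expectation of the fermion of a
second page as its coefficient function. The form is closed and can be slid
along the line, whatever the spins on the line are. We use it twice. With two
pages, it shows that clusters cross the line at every scale. With three
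pages, it shows that the conditional fermion keeps its sign over all large
scales, and this sign is an order parameter.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Critical Ising model on a book}

A book with $N$ pages is obtained from $N$ copies of the half-plane
$\Z \times \Z_{\ge 0}$ by identifying their boundary lines. The common line
is the spine. A book with two pages is the square lattice, on which the Ising
model has no spontaneous magnetization at the critical inverse temperature
\[
\beta = \tfrac12 \log(1+\sqrt2).
\]
This article is about the effect of a third page.

Full definitions are in Section~\ref{sec: domains}. In brief, a configuration
$\sigma$ of $\pm1$ spins has weight
$\exp(\sum_{e=\{u,v\}} J_e \sigma_u \sigma_v)$, and there are three kinds of
edges. Those in the spine have coupling $J \ge 0$, those that attach a page
to the spine have coupling $g>0$, and all others have the critical coupling
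$\beta$. The homogeneous book is the case $J=g=\beta$.

Let $\book_N^{(L)}$ be the finite book whose pages are squares of side $L$,
with free boundary conditions, and let $\sigma_0, \sigma_L$ be the spins at
the ends of its spine. Our main result, Theorem~\ref{thm: main}, is that
\begin{equation}\label{eq: intro}
\inf_{L \ge 1} \, \av{\sigma_0 \sigma_L}_{\book_N^{(L)}} > 0
\qquad \text{for all } N \ge 3, \; J \ge 0, \; g>0 .
\end{equation}
It follows that the infinite book has positive spontaneous magnetization.
The example of the square lattice shows that the condition $N\ge3$ cannot be
weakened.

\subsection{Predictions from boundary conformal field theory}

The following background is not used in the proofs. The spin on a free
boundary has scaling dimension $\frac12$, so a coupling between two pages
along a line is marginal. For two pages it stays marginal, and gives a defect
line with continuously varying exponents~\cite{Bar79}. For three or more
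pages, renormalization group calculations indicate that it becomes marginally
relevant~\cite{Car91, ITB91}. The spine should then order however weak the
gluing is, and the phase transition should be discontinuous.

The same question arises for R\'enyi entropies of the critical Ising chain,
where the book with $N$ pages corresponds to the R\'enyi index $N/2$.
St\'ephan, Misguich, and Pasquier~\cite{SMP10} studied it numerically in that
setting; see also~\cite{Raj26}. For a junction of three quantum Ising chains,
Tsvelik~\cite{Tsv13} related the marginal flow to the Kondo effect.

\subsection{The role of the third page}

Given the spins $s$ on the spine, the pages are independent. Let $Z(s)$ be
the partition function of one page, let $s^x$ be obtained from $s$ by
flipping the spins at $0,\ldots,x$, and put
\[
\rho_x(s) = Z(s^x)/Z(s).
\]
We show that for \emph{every} $s$, the fermion in a page is close to plus or
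minus the fermion for constant boundary spins at any scale at which the
average of $\rho_x(s)^2$ is small.

The square is what separates two pages from three. Take $J=0$, so that the
law of $s$ is proportional to $Z(s)^N$. For $N=2$ the mean of $\rho_x^2$ is
exactly~$1$. For $N=3$ it is the correlation of disorder lines in pages $1$
and $2$, and any circuit around $x$ through pages $1$ and $3$ frustrates
them. So the mean decays like a power of the scale, and the fermion is
unlikely to change its sign at any large scale.

\subsection{Related work and original contribution}

The closest earlier work is by Duminil-Copin, Garban, and
Tassion~\cite{DGT23}. They proved that the transition on a book is
discontinuous when the number of pages is large enough, and that three pages
suffice for the Ising model if the coupling along the spine is large enough.
To our knowledge the homogeneous three-page book has remained open, as has
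the regime of weak gluing. Theorem~\ref{thm: main} settles both. Our proof
does not use the results of~\cite{DGT23}.

The method starts from an idea of Ameen, Kyt\"ol\"a, and Park~\cite{AKP21}.
They multiply the Ising fermion by an s-holomorphic coefficient function with
Riemann boundary values. The resulting $1$-form is closed and has zero
integral along the boundary, so that contours can be deformed and slid. Their
boundary spins are constant on each boundary segment, and their coefficient
functions are deterministic. Here the boundary spins are random and may
change at every site, and the coefficient function is supplied by another
page, which sees the same spins.

The expected primitive of our form is Smirnov's integral of the square of an
s-holomorphic function~\cite{Smi10}. Its sub- and superharmonicity are due to
Smirnov, and the boundary modification and regularity theory to Chelkak and
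Smirnov~\cite{ChSm12}. We use the order-disorder description of
fermions~\cite{KaCe71, Mer01, CCK17}. Duminil-Copin, Hongler, and
Nolin~\cite{DHN11} used the same primitive to bound crossing probabilities,
and Section~\ref{sub: two pages} follows their strategy. The new steps are to
apply these tools to arbitrary boundary spins, to recognize the boundary
error as a two-page disorder correlation, and to control it with the third
page.

\subsection{Organization of this work}

Section~\ref{sec: domains} fixes the notation and lists the known results
that we use. Section~\ref{sec: forms} constructs the $1$-form and its
primitive for a fixed spine configuration. In Section~\ref{sec: disorder} we
prove a crossing estimate for two pages and deduce the decay of $\rho_x^2$
for three pages. Section~\ref{sec: sign} shows that this decay fixes the sign
of the fermion. The main theorem is proven in Section~\ref{sec: order}.

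\section{Lattice domains and the Ising model}
\label{sec: domains}

This section contains the definitions and the cited inputs. We regard $\Z^2$
as a subset of $\C$. Constants $c, C>0$ may change from line to line and may
depend on $g$, but never on the size of the domain or on the spine
configuration.

\subsection{Pages and books}

For $L,M\ge1$, the \term{page} $\page_{L,M}$ has the vertex set
$\{0,\ldots,L\}\times\{0,\ldots,M\}$. Its edges are the nearest neighbor
pairs, except those with both ends in row $0$. Row $0$ is the \term{spine},
and we write $x$ for its vertex $(x,0)$. Edges that touch the spine have
coupling $J_e=g$, and the others have $J_e=\beta$. The \term{free boundary}
consists of the vertices $(x,y)$ with $y\ge1$ such that $x\in\{0,L\}$ or
$y=M$.

\subsubsection*{Faces and corners}
The \term{faces} are the points $(x+\frac12,y+\frac12)$ with
$-1\le x\le L$ and $0\le y\le M$. Such a face is \term{outer} if
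$x\in\{-1,L\}$ or $y=M$. The faces $f_x=(x+\frac12,\frac12)$,
$0\le x\le L-1$, are the \term{bottom} faces, and the remaining faces are
\term{inner}. A \term{corner} of \term{type} $j\in\{0,1,2,3\}$ is a pair
$(v,f)$ of a vertex and a face with
\[
f = v + 2^{-1/2} e^{\ii (2j+1)\pi/4}.
\]
The types $0,1,2,3$ thus mean that $f$ is to the northeast, northwest,
southwest, or southeast of $v$. Each edge is surrounded by four corners, one
of each type.

\subsubsection*{Conditioning on the spine}
Write $\sigma_e=\sigma_u\sigma_v$ for $e=\{u,v\}$. For
$s\in\{\pm1\}^{\{0,\ldots,L\}}$, let $Z(s)$ be the sum of
$\exp(\sum_e J_e\sigma_e)$ over the configurations on the page that equal $s$
on the spine. Let $\av{\cdot}_s$ be the corresponding expectation. Note that
$Z(-s)=Z(s)$.

The \term{book} $\book_N^{(L)}$ consists of $N$ copies of $\page_{L,L}$ with
their spines identified, together with edges $\{x,x+1\}$ of coupling $J$.
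Superscripts $(1),(2),\ldots$ indicate the page. Until
Section~\ref{sec: order} we take $J=0$. The spine then has the law
\[
\PR_N[s] \propto Z(s)^N ,
\]
with expectation $\EX_N$, and given $s$ the pages are independent with
expectation $\av{\cdot}_s$.

The \term{spontaneous magnetization} $m^*$ of the infinite book is the
decreasing limit, as $L\to\infty$, of the mean of $\sigma_0$ when all spins
with $|x|\ge L$ or $y\ge L$ are fixed to $+1$.

\subsection{Known results}
\label{sub: known}

We use the Griffiths inequalities and monotonicity in the boundary
conditions~\cite{FV17}. We also use the random-cluster measure $\phi$ with
cluster weight $2$ and edge parameters $p_e=1-e^{-2J_e}$, see~\cite{Gri06}.
It satisfies the FKG inequality, and it increases with the couplings and with
the wiring of the boundary. The expectation of $\prod_{v\in S}\sigma_v$ is
the $\phi$-probability that every cluster contains an even number of points
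of $S$. For a set $\gamma$ of edges,
\begin{equation}\label{eq: frustration}
\Big\langle \prod_{e\in\gamma} e^{-2J_e\sigma_e} \Big\rangle
= \phi\big[\text{no open cycle has an odd number of edges in }\gamma\big].
\end{equation}
Indeed, the insertion changes the sign of the couplings on $\gamma$. Expand
$e^{\pm J_e\sigma_e}=e^{J_e}(1-p_e+p_e\mathbf 1_{\sigma_e=\pm1})$. The
constraints imposed by the open edges have two solutions per cluster if there
is no such cycle, and no solution otherwise.

On $\Z^2$ with all couplings equal to $\beta$, we need two facts.
\begin{itemize}
\item[(A)] For rectangles of bounded aspect ratio, the random-cluster
probability of an open crossing in either direction is bounded below, even
with free boundary conditions \cite[Theorem~1]{DHN11}.
\item[(B)] The magnetization $m(r)$ at the center of $[-r,r]^2$ with plus
boundary conditions tends to $0$ as $r\to\infty$. This classical fact also
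follows from~\cite{DHN11}.
\end{itemize}
One regularity theorem from~\cite{ChSm12} is quoted as Theorem~\ref{thm: CS}.
For simple random walk we use the invariance principle, the Harnack
inequality, and standard bounds on hitting probabilities~\cite{LaLi10}.

\section{Fermion valued discrete $1$-forms}
\label{sec: forms}

In this section we work in one page $\page_{L,M}$ and fix an arbitrary spine
configuration $s$. We build a closed and slidable $1$-form and study its
primitive.

\subsection{Fermions in a page}

For a face $f$, the \term{disorder variable} $\mu_f$ is the product of
$e^{-2J_e\sigma_e}$ over the vertical edges $e$ that meet the horizontal
half-line going left from $f$. Define $\tilde\mu_f$ in the same way with the
half-line going right. The \term{fermion} at a corner and its expectation are
\[
\chi(v,f)=\sigma_v\,\mu_f, \qquad X(v,f)=\av{\chi(v,f)}_s .
\]
We write $X_j(v)$ for the value at the corner of type $j$ at $v$. For a
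bottom face, $\mu_{f_x}$ has the effect of flipping the spine spins at
$0,\ldots,x$. With $s^x$ the flipped configuration, we get
\begin{equation}\label{eq: rho}
\rho_x:=\av{\mu_{f_x}}_s=\frac{Z(s^x)}{Z(s)}>0,
\qquad X(x,f_x)=s_x\rho_x, \qquad X(x+1,f_x)=s_{x+1}\rho_x .
\end{equation}

\begin{lem}\label{lem: propagation}
The function $X$ has the following properties.
\begin{itemize}
\item[(a)] For a vertical edge $e=\{v,v'\}$ with $v'=v+\ii$,
\begin{align*}
X_0(v)&=\cosh(2J_e)\,X_1(v)-\sinh(2J_e)\,X_2(v'),\\
X_3(v')&=\cosh(2J_e)\,X_2(v')-\sinh(2J_e)\,X_1(v).
\end{align*}
\item[(b)] For a horizontal edge $e=\{v,v'\}$ with $v'=v+1$,
\[
X_0(v)=X_2(v')-\sqrt2\,X_3(v),\qquad X_1(v')=\sqrt2\,X_2(v')-X_3(v).
\]
\item[(c)] We have $X(v,f)=\pm\av{\sigma_v\tilde\mu_f}_s$, with the plus sign
if $v$ is below $f$ and the minus sign if it is above. At an outer face,
$X(v,f)=\av{\sigma_v}_s$, except that $X_3(v)=-\av{\sigma_v}_s$ for $v$ in
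column $L$.
\end{itemize}
\end{lem}

\begin{proof}
We use $e^{-2J_e\sigma_e}=\cosh 2J_e-\sigma_e\sinh 2J_e$, and
$\cosh2\beta=\sqrt2$, $\sinh2\beta=1$.

For (a), let $f$ and $f'$ be the faces to the left and right of $e$. Then
$\mu_{f'}=\mu_f\,e^{-2J_e\sigma_e}$. Multiply by $\sigma_v$ or $\sigma_{v'}$.

For (b), let $f$ and $f'$ be the faces below and above $e$. Let $\tau$ flip
$\sigma_v$ and all spins to the left of $v$ in its row. This multiplies the
Boltzmann weight by $\mu_f\mu_{f'}e^{-2\beta\sigma_e}$ and inverts
$\mu_{f'}$. Hence, for any function $O$ of the spins,
\[
\av{\mu_{f'}\,O}_s=\av{\mu_f\,(\sqrt2-\sigma_e)\,(O\circ\tau)}_s .
\]
Take $O=\sigma_v$ and $O=\sigma_{v'}$.

For (c), flip all spins above the horizontal line through $f$. This
multiplies the weight by $\mu_f\tilde\mu_f$ and inverts $\mu_f$, which gives
the first claim. The second follows since $\mu_f=1$ for the outer faces on
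the left and on top, and $\tilde\mu_f=1$ for those on the right.
\end{proof}

\subsubsection*{S-holomorphicity}
We extend vectors $p=(p_0,\ldots,p_3)\in\R^4$ to all indices by
$p_{j+4}=-p_j$. Consider the plane
\[
\Pi=\big\{p \;\big|\; p_{j-1}+p_{j+1}=\sqrt2\,p_j \text{ for all } j\big\}
=\big\{\big(\re(e^{\ii(2j+1)\pi/8}F)\big)_j \;\big|\; F\in\C\big\}.
\]
For an edge $e$ with coupling $\beta$, parts (a) and (b) say that the four
values of $X$ around $e$, indexed by type, form a vector of $\Pi$. So there
is a unique $F(e)\in\C$ such that
\begin{equation}\label{eq: F}
X(v,f)=\re\big(e^{\ii(2j+1)\pi/8}F(e)\big)
\end{equation}
at each corner $(v,f)$ around $e$, where $j$ is its type. Two edges that
share a corner have the same projection~\eqref{eq: F} there. Up to a constant
phase, this is the definition of $F$ being \term{s-holomorphic}.

\subsection{Closed and slidable $1$-forms}

A \term{coefficient function} is a real function $Y$ on the corners that
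satisfies the relations (a) and (b) of Lemma~\ref{lem: propagation}. It has
\term{Riemann boundary values} for $s$ if
$s_xY(x,f_x)=s_{x+1}Y(x+1,f_x)$ for $0\le x\le L-1$. A \term{contour} is a
path that alternates between vertices and faces, each step being a corner.
The integral of the $1$-form $Y\chi$ is the sum of $\pm Y(v,f)\chi(v,f)$ over
the steps, with the plus sign for steps from a vertex to a face. The next
statement is our version of the closedness and slidability in~\cite{AKP21}.

\begin{prop}\label{prop: closed}
If $Y$ is a coefficient function, the integral of $Y\chi$ around the four
corners of any edge has zero expectation. If $Y$ has Riemann boundary values
for $s$, the integral along each contour $(x,f_x,x+1)$ vanishes.
\end{prop}

\begin{proof}
Let $e=\{v,v'\}$ separate the faces $f$ and $f'$. Because
$\cosh^2-\sinh^2=1$, relations (a) and (b) give
\[
Y(v,f)^2-Y(v',f)^2=Y(v,f')^2-Y(v',f')^2
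\]
for every coefficient function. Polarizing this identity with $Y$ and $X$
gives the first claim. The second integral equals
$\big(s_xY(x,f_x)-s_{x+1}Y(x+1,f_x)\big)\mu_{f_x}=0$.
\end{proof}

By Lemma~\ref{lem: propagation} and~\eqref{eq: rho}, $X$ is itself a
coefficient function with Riemann boundary values for $s$. In a book, the
choice $Y=X$ amounts to the form $\chi^{(1)}\chi^{(2)}$ with one of the two
pages averaged out. We use this choice from now on.

\begin{cor}\label{cor: H}
There is a function $H=H_s$ on the vertices and faces such that
\begin{equation}\label{eq: H}
H(f)-H(v)=X(v,f)^2
\end{equation}
at every corner, and
\begin{align*}
&H=0 \text{ on the spine}, && H=1\text{ on the outer faces},
&& H(f_x)=\rho_x^2,\\
&H\ge0 \text{ on row } 1, && H(v)=1-\av{\sigma_v}_s^2
\text{ on the free boundary.}
\end{align*}
\end{cor}

\begin{proof}
The corners are the edges of a connected plane graph whose bounded faces are
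the quadrilaterals around the edges of the page. By closedness,
\eqref{eq: H} has a solution, unique up to a constant. By slidability it is
constant on the spine, and we take this constant to be $0$. Consecutive outer
faces share a vertex, so $H$ is constant on the outer faces by
Lemma~\ref{lem: propagation}(c). The constant is $X_1(0)^2=s_0^2=1$. The
values at $f_x$ and on the free boundary now follow from~\eqref{eq: rho} and
Lemma~\ref{lem: propagation}(c). Finally, a vertex $v$ in row $1$ is adjacent
to some $f_x$, and $|X(v,f_x)|\le\av{\mu_{f_x}}_s=\rho_x$.
\end{proof}

By~\eqref{eq: F}, for an edge $e=\{v,v'\}$ with coupling $\beta$ and a face
$f$ next to it,
\begin{equation}\label{eq: dH}
H(v')-H(v)=X(v,f)^2-X(v',f)^2=2^{-1/2}\,\re\big(F(e)^2\,(v'-v)\big).
\end{equation}

\subsection{Sub- and superharmonicity}

Let $\Delta H$ be the sum of the differences of $H$ to the neighboring faces,
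or to the neighboring vertices in the page. For a vertex $v$ put
$n(v)=4-\deg v$. Let $\kappa=2\sqrt2-2$ and
\[
Q(p)=(p_0-\sqrt2\,p_1+p_2)^2+(p_2-\sqrt2\,p_3-p_0)^2
=4\operatorname{dist}(p,\Pi)^2 .
\]
The identities below are known~\cite{Smi10, ChSm12}. We include the
calculation, which does not depend on $s$ or $g$.

\begin{lem}\label{lem: Laplacian}
At an inner face $f$, and at a vertex $v$ in a row $y\ge2$, we have
\[
\Delta H(f)=Q(p), \qquad \Delta H(v)+\kappa\,n(v)\big(1-H(v)\big)=-Q(p),
\]
where $p$ is the vector of the four values of $X$ at the corners of $f$,
respectively of $v$, indexed by type.
\end{lem}

\begin{proof}
Let $q(a,b)=a^2+b^2-2\sqrt2\,ab$, so that
$\sum_{j=0}^3q(p_j,p_{j+1})=Q(p)$. All edges involved have coupling $\beta$.

Each side of $f$ carries two corners of $f$, of types $j$ and $j+1$ modulo
$4$. Let $u$ be the vertex of the first, and $f'$ the face across that side.
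The corner $(u,f')$ has type $j-1$, so $X(u,f')=\pm(\sqrt2\,p_j-p_{j+1})$.
Therefore
\[
H(f')-H(f)=(\sqrt2\,p_j-p_{j+1})^2-p_j^2=q(p_j,p_{j+1}).
\]
Summing over the sides gives the first identity.

An edge $\{v,v'\}$ separates two corners of $v$, of types $j$ and $j+1$. The
face of the second forms a corner of type $j+2$ with $v'$. Therefore
\[
H(v')-H(v)=p_{j+1}^2-(\sqrt2\,p_{j+1}-p_j)^2=-q(p_j,p_{j+1}).
\]
If the edge between these two corners is missing from the page, then
$p_j=p_{j+1}=\pm\av{\sigma_v}_s$ by Lemma~\ref{lem: propagation}(c). In that
case $-q(p_j,p_{j+1})=\kappa\av{\sigma_v}_s^2=\kappa(1-H(v))$. Summing over
$j$ gives the second identity.
\end{proof}

Let $\hm(f,\cdot)$ be the law of the first non-inner face visited by simple
random walk on the faces started from $f$, and put
\begin{equation}\label{eq: U}
U(f)=U_s(f)=\sum_{x=0}^{L-1}\hm(f,f_x)\,\rho_x(s)^2 .
\end{equation}

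\begin{cor}\label{cor: bounds}
We have $H\ge0$ everywhere, and $H(f)\le\hm(f,\mathrm{outer})+U(f)$ on the
faces. For $v$ in the top row, $\av{\sigma_v}_s^2\le 1/(\kappa M)$.
\end{cor}

\begin{proof}
The upper bound on faces is the maximum principle for the subharmonic
function $H$. On the vertices, $w=1-H$ satisfies
$\Delta w-\kappa n w\ge0$ in the rows $y\ge2$, and $w\le1$ in row $1$. The
function
\[
b(x,y)=\frac{M-y+1/\kappa}{M-1+1/\kappa}
\]
satisfies $\Delta b-\kappa n b\le0$ in the rows $y\ge2$, and $b=1$ in row
$1$. So $w\le b\le1$ in the rows $y\ge1$. This gives $H\ge0$ on the vertices,
and then on the faces by~\eqref{eq: H}. In the top row,
$\av{\sigma_v}_s^2=w(v)\le(\kappa(M-1)+1)^{-1}\le 1/(\kappa M)$.
\end{proof}

\section{Disorder correlations on the spine}
\label{sec: disorder}

The goal of this section is the decay of $\EX_3[\rho_x^2]$. We first use the
primitive $H$ in the two-page book, where $\rho_x^2$ does not decay, to show
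that open paths cross the spine. From now on $M=L$ unless stated otherwise.

\subsection{Crossings of the two-page book}
\label{sub: two pages}

The next lemma says that a change of sign on the spine makes $H$ strictly
subharmonic nearby.

\begin{lem}\label{lem: kink}
For $1\le x\le L-2$ and every $s$,
\[
\rho_x^2\,\mathbf 1_{s_x\ne s_{x+1}}\le C\sum_{j=-1}^{1}\Delta H(f_{x+j}+\ii).
\]
\end{lem}

\begin{proof}
Let $e_x=\{(x,1),(x+1,1)\}$. Apply the second relation of
Lemma~\ref{lem: propagation}(a) to the edge above the spine vertex $x$.
By~\eqref{eq: rho} and~\eqref{eq: F},
\[
\sinh(2g)\,s_x\rho_{x-1}
=\cosh(2g)\re\big(e^{5\ii\pi/8}F(e_{x-1})\big)
-\re\big(e^{7\ii\pi/8}F(e_x)\big).
\]
Subtract the same identity with $x+1$ in place of $x$. If $s_x\ne s_{x+1}$,
then $|s_x\rho_{x-1}-s_{x+1}\rho_x|=\rho_{x-1}+\rho_x$, and hence
\[
\sinh(2g)\,\rho_x\le\cosh(2g)\,|F(e_{x-1})-F(e_x)|+|F(e_x)-F(e_{x+1})| .
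\]
Now let $e,e'$ be sides of an inner face $f$ with corner values $p$. The
difference $F(e)-F(e')$ is a linear function of $p$ that vanishes on $\Pi$.
By Lemma~\ref{lem: Laplacian}, $|F(e)-F(e')|^2\le C\,\Delta H(f)$. The edges
$e_{x-1},e_x,e_{x+1}$ are the lower sides of the three faces in the
statement, and consecutive faces share a vertical side. The lemma follows.
\end{proof}

Draw $\book_2^{(L)}$ as the plane graph $[0,L]\times[-L,L]$, with one page
above the spine and one below. For even $L$, let $V_L$ be the event that an
open path joins row $-L/2$ to row $L/2$ while staying between these rows.

\begin{prop}\label{prop: crossing}
For all multiples $L$ of $8$, the random-cluster measure of $\book_2^{(L)}$
satisfies $\phi[V_L]\ge c$.
\end{prop}

\begin{proof}
Since $s\mapsto s^x$ is an involution,
$\EX_2[\rho_x^2\,\psi(s)]=\EX_2[\psi(s^x)]$ for any function $\psi$. In
particular
\[
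\EX_2[\rho_x^2]=1,\qquad
\EX_2\big[\rho_x^2\,\mathbf 1_{s_x\ne s_{x+1}}\big]
=\PR_2[s_x=s_{x+1}]\ge\tfrac12 ,
\]
where the inequality is Griffiths'. So $\bar H=\EX_2[H_s]$ equals $1$ on all
non-inner faces. It is subharmonic on the inner faces, and by
Lemma~\ref{lem: kink},
$\sum_{j=-1}^{1}\Delta\bar H(f_{x+j}+\ii)\ge c$ for $1\le x\le L-2$.

Let $G$ be the Dirichlet Green's function of $-\Delta$ on the inner faces.
Let $v=(L/2,L)$ and $f=v+\frac{1-\ii}{2}$. By gambler's ruin estimates at the
top and at the bottom, and the Harnack inequality in between,
$G(f,f_x+\ii)\ge cL^{-2}$ for $L/4\le x\le 3L/4$. Therefore
\[
1-\bar H(f)=\sum_{f'}G(f,f')\,\Delta\bar H(f')\ge\frac cL .
\]
For every $s$ we have $\av{\sigma_v}_s^2=1-H(v)\ge1-H(f)$. Averaging, we get
\begin{equation}\label{eq: two point}
\phi\big[v^{(1)}\leftrightarrow v^{(2)}\big]
=\big\langle\sigma_v^{(1)}\sigma_v^{(2)}\big\rangle
=\EX_2\big[\av{\sigma_v}_s^2\big]\ge\frac cL .
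\end{equation}

For $k=1,2$, let $T_k$ be the set of edges of page $k$ with an endpoint at
distance more than $L/2$ from the spine. If $v^{(1)}\leftrightarrow v^{(2)}$,
then $V_L$ occurs, and each $v^{(k)}$ is joined within $T_k$ to row $L/2$ of
its page. The event $V_L$ does not depend on $T_1\cup T_2$. Given all edges
outside $T_k$, the connection in $T_k$ is most likely when row $L/2$ is
wired. Its probability is then the magnetization at $v$ in a copy of
$\page_{L,L/2}$ with $g=\beta$ and $s\equiv+1$. By
Corollary~\ref{cor: bounds} this is at most $(\kappa L/2)^{-1/2}$. Hence
\[
\phi\big[v^{(1)}\leftrightarrow v^{(2)}\big]\le\frac{2}{\kappa L}\,\phi[V_L],
\]
and we conclude by~\eqref{eq: two point}.
\end{proof}

\subsection{Decay in the three-page book}

Let $d(x)=\min(x,L-x)$.

\begin{prop}\label{prop: decay}
There are $K<\infty$ and $a\in(0,\frac12]$, depending only on $g$, such that
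\begin{equation}\label{eq: decay}
\EX_3[\rho_x^2]\le K\,(1+d(x))^{-a}\qquad\text{for } 0\le x\le L-1 .
\end{equation}
\end{prop}

\begin{proof}
By conditional independence, $\EX_3[\rho_x^2]$ is the expectation of
$\mu_{f_x}^{(1)}\mu_{f_x}^{(2)}$ in $\book_3^{(L)}$. Let $\gamma$ be the set
of edges in these two disorder variables. Draw pages $1$ and $3$ in the
plane, with page $1$ above the spine. A circuit in these two pages that
surrounds $f_x$ crosses the half-line to the left of $f_x$ an odd number of
times, and it uses no edge of page $2$. So it has an odd number of edges in
$\gamma$. By~\eqref{eq: frustration},
\[
\EX_3[\rho_x^2]\le
\phi\big[\text{no open circuit in pages $1$ and $3$ surrounds } f_x\big].
\]

For $r\in\{8,8^2,\ldots\}$ with $2r\le d(x)$, let $A_r$ be the union of the
rectangles
\begin{align*}
&[x-2r,x-r]\times[-r,r], && [x+r,x+2r]\times[-r,r],\\
&[x-2r,x+2r]\times[r/4,r/2], && [x-2r,x+2r]\times[-r/2,-r/4].
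\end{align*}
The first two are copies of $\book_2^{(r)}$. Suppose that the event $V_r$
occurs in both, and that the last two are crossed horizontally. Then $A_r$
contains an open circuit around $f_x$. By Proposition~\ref{prop: crossing},
fact (A), monotonicity, and the FKG inequality, this has probability at least
some $c>0$ under the free random-cluster measure of $A_r$.

The sets $A_r$ are disjoint. Setting all other couplings to zero shows that
$\phi$ dominates the product of their free measures. So the probability of
having no circuit is at most $(1-c)^n$, where $n\ge\log_8 d(x)-2$ is the
number of admissible $r$.
\end{proof}

\section{The sign of the fermion}
\label{sec: sign}

We now show that~\eqref{eq: decay} forces the fermion to have one sign along
a path from one end of the spine to the other. The path and the quantity that
we follow are
\[
v_x=(x,d(x)),\qquad \xi_x=\xi_x(s)=X_1(v_x).
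\]
Let $\Lambda_x$ be the set of vertices and faces within $\ell^\infty$-distance
$d(x)/2$ of $v_x$, and let $\hat U_x$ be the maximum of $U$ over the faces in
$\Lambda_x$. By Corollary~\ref{cor: bounds} and~\eqref{eq: H},
\begin{equation}\label{eq: H bounded}
0\le H\le1+\hat U_x\qquad\text{on }\Lambda_x .
\end{equation}

\subsection{Estimates for a fixed spine configuration}

We quote the following regularity theorem in the form in which we need it.

\begin{thm}[{\cite[Theorem~3.12]{ChSm12}}]\label{thm: CS}
Let $F$ be s-holomorphic in a box of radius $R$, larger than an absolute
constant, and let $H$ be related to $F$ by~\eqref{eq: F} and~\eqref{eq: H}.
If $|H|\le B$ on the vertices and faces of the box, then in the concentric
box of radius $R/2$,
\[
|F(e)|\le C\,B^{1/2}R^{-1/2},\qquad |F(e)-F(e')|\le C\,B^{1/2}R^{-3/2}
\]
for all edges $e,e'$ that share a corner. The constant $C$ is absolute.
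\end{thm}

Together with~\eqref{eq: H bounded}, this gives for large $d(x)$ and every $s$
\begin{equation}\label{eq: xi upper}
\xi_x^2\le C\,(1+\hat U_x)/d(x).
\end{equation}

Let $h_L$ be the bounded harmonic function on the continuum square $(0,L)^2$
with boundary values $0$ on the bottom side and $1$ on the other three sides.

\begin{lem}\label{lem: h}
There is an absolute $c_0>0$ such that $\partial_yh_L(x,y)\ge c_0/d(x)$
whenever $0<x<L$ and $d(x)\le y\le\frac32d(x)$.
\end{lem}

\begin{proof}
By scaling and symmetry we may take $L=1$ and $x\le\frac12$. The maximum
principle gives $h_1(z+\ii t)\ge h_1(z)$ for $t>0$. So the harmonic function
$\partial_yh_1$ is nonnegative, and hence positive in the open square. This
proves the claim for $x$ bounded away from $0$. Near the origin,
$h_1(z)-\frac2\pi\arg z$ is bounded and vanishes on both sides of the square.
By reflection it has bounded gradient there. Since
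$\partial_y\arg z=x/|z|^2$, the claim also holds for small $x$.
\end{proof}

\begin{lem}\label{lem: sandwich}
For every $\eps>0$ there is $r_\eps$ such that the following holds for all
$L$ and $s$. If $d(x)\ge r_\eps$, then every vertex $v\in\Lambda_x$ satisfies
\[
h_L(v)-\eps\le H(v)\le h_L(v)+\eps+\hat U_x .
\]
\end{lem}

\begin{proof}
Choose a face $f\in\Lambda_x$ adjacent to $v$. By Corollary~\ref{cor: bounds},
\[
H(v)\le H(f)\le\hm(f,\mathrm{outer})+\hat U_x .
\]
For the lower bound, run simple random walk on the vertices from $v$ until it
reaches row $1$ or the free boundary. Until then $H$ is superharmonic, by
Lemma~\ref{lem: Laplacian}. In row $1$ we have $H\ge0$. At a vertex $u$ of
the free boundary in a row $y\ge2$, monotonicity and the Griffiths
inequalities give $|\av{\sigma_u}_s|\le m(y-1)$. Thus
$H(u)\ge1-m(y-1)^2$. Consequently
\[
H(v)\ge\big(1-m(t)^2\big)\,
\PR\big[\text{the walk stops on the free boundary above row } t\big]
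\]
for $t=\lfloor d(x)^{1/2}\rfloor$, and $m(t)\to0$ by fact (B).

It remains to see that the two random walk probabilities, neither of which
depends on $s$, differ from $h_L(v)$ by $o(1)$ as $d(x)\to\infty$. Take any
sequence with $d(x)\to\infty$. Place the origin at the nearer end of the
spine and rescale by $d(x)$. Along a subsequence, the page converges to a
square or a quadrant, and $v$ converges to an interior point. Brownian motion
from that point exits in finite time, and almost surely not at a corner. By
the invariance principle, both probabilities and $h_L(v)$ converge to the
probability that it does not exit through the bottom side.
\end{proof}

\begin{prop}\label{prop: sign}
There are constants $\eta>0$ and $r_0$ such that the following holds for all
$L$ and $s$. If $d(x)\ge r_0$ and $\hat U_x\le\eta$, then
\[
\xi_x^2\ge\frac{c_0}{2d(x)}\qquad\text{and}\qquad\xi_x\,\xi_{x+1}>0 .
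\]
\end{prop}

\begin{proof}
Write $d=d(x)$, and take $\eta\le1$ and $r_0$ large. Then $0\le H\le2$ on
$\Lambda_x$, and Theorem~\ref{thm: CS} applies there. Consider the increments
\[
\delta_j=H\big(v_x+\ii(j+1)\big)-H(v_x+\ii j).
\]
By~\eqref{eq: dH} and Theorem~\ref{thm: CS}, there is an absolute $C_1$ such
that $|\delta_j-\delta_0|\le C_1j/d^2$ for $0\le j\le d/8$. Set
\[
\theta=\min\Big(\frac18,\frac{c_0}{4C_1}\Big),\qquad
\eta=\min\Big(1,\frac{c_0\theta}{8}\Big),\qquad
\eps=\frac{c_0\theta}{16},\qquad \ell=\lceil\theta d\rceil ,
\]
and require $r_0\ge r_\eps$. Lemmas~\ref{lem: h} and~\ref{lem: sandwich} give
\[
\sum_{j=0}^{\ell-1}\delta_j=H(v_x+\ii\ell)-H(v_x)
\ge\frac{c_0\ell}{d}-2\eps-\eta\ge\frac{3c_0\ell}{4d}.
\]
Each $\delta_j$ in the sum is at most $\delta_0+c_0/(4d)$, so
$\delta_0\ge c_0/(2d)$. By~\eqref{eq: dH},
$\delta_0=X_1(v_x)^2-X_2(v_x+\ii)^2\le\xi_x^2$, which proves the first claim.

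The numbers $\xi_x$ and $\xi_{x+1}$ are the same projection~\eqref{eq: F} of
$F$ at two edges a bounded distance apart. By Theorem~\ref{thm: CS},
$|\xi_{x+1}-\xi_x|\le Cd^{-3/2}$. For large $r_0$ this is less than
$|\xi_x|$, which proves the second claim.
\end{proof}

\subsection{Summing over scales}

The next statement uses nothing about the law of $s$ except the decay of
$\rho_x^2$.

\begin{prop}\label{prop: correlation}
For every $K<\infty$ and $a\in(0,\frac12]$ there is an integer $r\ge1$ with
the following property. If $L\ge2r$, and if $\PR$ is any law of $s$ such that
$\EX[\rho_x^2]\le K(1+d(x))^{-a}$ for all $x$, then
\[
\EX[\xi_r\,\xi_{L-r}]\ge\frac{c_0}{4r}.
\]
\end{prop}

\begin{proof}
In this proof constants may depend on $K$ and $a$. For large $k$ with
$2^k\le L/2$, let $W_k$ be the maximum of $\hat U_x$ over all $x$ with
$2^k\le d(x)<2^{k+1}$. Let $f^-$ and $f^+$ be faces adjacent to $v_{2^k}$ and
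$v_{L-2^k}$. The function $U$ is nonnegative and harmonic on the inner faces.
Every face that enters the definition of $W_k$ is joined to $f^-$ or $f^+$ by
a path of length $O(2^k)$ at distance at least $c2^k$ from the boundary. The
Harnack inequality therefore gives $W_k\le C\,(U(f^-)+U(f^+))$.

Comparison with the half-plane shows that $\hm(f^\pm,f_x)\le C2^{-k}$ for all
$x$. Splitting the sum~\eqref{eq: U} according to whether $d(x)\le2^k$, we
obtain
\[
\EX[W_k]\le C2^{-k}\sum_{j=0}^{2^k}(1+j)^{-a}+C2^{-ka}\le C2^{-ka}.
\]

Let $r=2^{k_0}\ge r_0$, and let $\mathcal G$ be the event that $W_k\le\eta$
for all $k\ge k_0$. By Markov's inequality, $\PR[\mathcal G^c]\le Cr^{-a}$.
On $\mathcal G$, Proposition~\ref{prop: sign} applies at every
$x\in[r,L-r]$. So $\xi_r$ and $\xi_{L-r}$ have the same sign, and
$\xi_r\xi_{L-r}\ge c_0/(2r)$. On $\mathcal G^c$ we
use~\eqref{eq: xi upper}, which gives
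$|\xi_r\xi_{L-r}|\le C(1+W_{k_0})/r$. Altogether
\[
\EX[\xi_r\,\xi_{L-r}]
\ge\frac{c_0}{2r}-\frac Cr\big(\PR[\mathcal G^c]+\EX[W_{k_0}]\big)
\ge\frac{c_0}{2r}-Cr^{-1-a}.
\]
The constant $C$ does not depend on $L$ or $k_0$, so it suffices to take
$k_0$ large.
\end{proof}

\section{Long-range order}
\label{sec: order}

It remains to pass from fermions to spins. In this section we allow $J\ge0$
again.

\begin{thm}\label{thm: main}
For every $g>0$ there is $c(g)>0$ such that for all $N\ge3$, $J\ge0$, and
$L\ge1$,
\[
\av{\sigma_0\sigma_L}_{\book_N^{(L)}}\ge c(g).
\]
The spontaneous magnetization of the infinite book satisfies $m^*\ge c(g)$.
\end{thm}

\begin{proof}
By the Griffiths inequalities it suffices to treat $N=3$ and $J=0$. Let $r$
be given by Propositions~\ref{prop: decay} and~\ref{prop: correlation}. It
depends only on $g$. The correlation is positive for each of the finitely
many $L<2r$, so assume that $L\ge2r$.

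Let $f$ and $f'$ be the faces to the northwest of $v_r$ and $v_{L-r}$, and
put
\[
A=\sigma^{(1)}_{v_r}\,\mu^{(1)}_{f},\qquad
B=\sigma^{(2)}_{v_{L-r}}\,\tilde\mu^{(2)}_{f'} .
\]
Their conditional expectations given $s$ are $\xi_r$ and $\xi_{L-r}$, the
latter by Lemma~\ref{lem: propagation}(c). They live in different pages, so
\[
\av{AB}=\EX_3[\xi_r\,\xi_{L-r}]\ge\frac{c_0}{4r}.
\]

Expand each factor $e^{-2\beta\sigma_e}$ as $\sqrt2-\sigma_e$. Then $A$ is a
linear combination of products of an odd number of spins from the set $D$ of
vertices of page $1$ in rows $r,r+1$ and columns $0,\ldots,r$. The same holds
for $B$ with the set $D'$ of vertices of page $2$ in rows $r,r+1$ and columns
$L-r,\ldots,L$. In each case the absolute values of the coefficients sum to
at most $(1+\sqrt2)^{r+1}$.

Let $S\subset D$ and $S'\subset D'$ have odd cardinality. If every cluster
contains an even number of points of $S\cup S'$, then some cluster meets both
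$S$ and $S'$. Hence
\[
\frac{c_0}{4r}\le\av{AB}\le(1+\sqrt2)^{2r+2}\,\phi[D\leftrightarrow D']
\le(1+\sqrt2)^{2r+2}\sum_{u\in D,\,u'\in D'}\av{\sigma_u\sigma_{u'}} .
\]
The sum has $(2r+2)^2$ terms, so one of them is at least a positive constant
that depends only on $g$. For that pair, the Griffiths inequalities give
\[
\av{\sigma_0\sigma_L}
\ge\av{\sigma_0\sigma_u}\av{\sigma_u\sigma_{u'}}\av{\sigma_{u'}\sigma_L}
\ge\big(\tanh\min(g,\beta)\big)^{4r+2}\av{\sigma_u\sigma_{u'}},
\]
because $u$ and $u'$ are joined to $0$ and $L$ by paths of at most $2r+1$
edges. This proves the first claim.

Finally, $\av{\sigma_0\sigma_L}$ is the mean of $\sigma_0$ in
$\book_N^{(L)}$ given $\sigma_L=+1$. By the Griffiths inequalities it is at
most the mean of $\sigma_0$ in the infinite book with all spins at
$|x|\ge L$ or $y\ge L$ fixed to $+1$. Letting $L\to\infty$ gives
$m^*\ge c(g)$.
\end{proof}

Since $g$ is arbitrary, the details of the gluing do not matter.

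\begin{cor}
Consider an infinite book with $N\ge3$ pages and nonnegative couplings.
Suppose that for some $k\ge1$ and $g_0>0$, all edges with both ends in rows
$y\ge k$ have coupling at least $\beta$, and all vertical edges below row $k$
have coupling at least $g_0$. Then $m^*>0$.
\end{cor}

\begin{proof}
Lower the couplings to $\beta$ and $g_0$, and to $0$ on the horizontal edges
below row $k$. This does not increase $m^*$. Summing over the spins in rows
$1,\ldots,k-1$ leaves the book with $J=0$ and $\tanh g=(\tanh g_0)^k$, to
which Theorem~\ref{thm: main} applies.
\end{proof}

\section{Conclusions and outlook}

We have shown that three critical Ising half-planes order along their common
boundary for any strength of gluing. The critical temperature of the
homogeneous book is that of the plane~\cite{DGT23}, so its phase transition
is discontinuous exactly when $N\ge3$. The proof rests on one closed and
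slidable $1$-form, whose coefficient function adapts to the spins on the
spine because it comes from another page.

Two questions are left open. First, the law $\PR_N\propto Z(s)^N$ makes sense
for real $N$, and the predictions of~\cite{SMP10} suggest order for all
$N>2$. Proposition~\ref{prop: correlation} applies to any law of the spine,
but our proof of Proposition~\ref{prop: decay} needs an integer number of
pages. Second, we expect that in the scaling limit the spin correlations in
each page become those with constant boundary spins, with a sign common to
all pages. We have not proven this.

\end{document}
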